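\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\def\eps{\varepsilon}
\def\ge{\geqslant}
\def\le{\leqslant}\def\CP{{\mathbb C}{\mathbb P}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Limit holonomy and almost nonnegative curvature operator]
{Limit holonomy and obstructions to almost nonnegative curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a holonomy group to any sequence of metrics with almost nonnegative curvature operator (ANCO), collapsing or not, and show that it controls the de Rham algebra. As a consequence, in every dimension $n\ge4$ there are closed manifolds of nonnegative sectional curvature which do not admit ANCO. This answers a question of Herrmann, Sebastian and Tuschmann.
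\end{abstract}

\maketitle

\section{Introduction}

This note is concerned with the topology of closed manifolds with almost nonnegative curvature operator, or ``ANCO'' manifolds, when no lower bound on the volume is imposed.

Under such a bound, R.~Bamler, E.~Cabezas-Rivas and B.~Wilking have shown that ANCO manifolds carry metrics of nonnegative curvature operator ([BCW19]), so they are classified. Without it, M.~Herrmann, D.~Sebastian and W.~Tuschmann found infinitely many further examples ([HST13]), and the collapsed case is the one needed in J.~Lott's structure theory ([Lo14]). Beyond the consequences of almost nonnegative sectional curvature, the only obstruction recorded in [HST13] is P.~B\'erard's estimate $b_p\le\binom np$ ([Be88]). For recent results on the Euler characteristic under additional hypotheses, see [Ca26] and [HZ26].

Question 4.2 of [HST13] asks whether there is any closed manifold with almost nonnegative sectional curvature which does not admit ANCO. Our first result says that there are many.

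\noindent {\bf Theorem 1} \thinspace {\it For each $n\ge4$ the manifold $(\CP^2\#\CP^2)\times T^{n-4}$, which has nonnegative sectional curvature, does not admit almost nonnegative curvature operator. In each dimension $n\ge6$, infinitely many homotopy types contain a closed manifold with almost nonnegative sectional curvature which does not admit almost nonnegative curvature operator.}

We know of no earlier examples of this kind. The obstruction comes from a general structure theorem. If the curvature operator is nonnegative, then by S.~Gallot and D.~Meyer ([GM75]) the real cohomology is the algebra of forms invariant under the holonomy group. This description survives collapse, up to a deformation in the sense of Definition 2.2 below.

\noindent {\bf Theorem 2} \thinspace {\it For every closed ANCO manifold $M^n$ there is a closed subgroup $G\subset O(n)$ such that the de Rham algebra of $M$ is an arbitrarily small deformation of the algebra $(\Lambda^*\R^n)^G$ of $G$-invariant forms.}

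We call $G$ a {\it limit holonomy group}. On the directions in which curvature persists, it acts as in a symmetric space (see Theorem 3.1). This leads to two sharp refinements of B\'erard's estimate. We write $b(M)$ for the sum of the real Betti numbers of $M$, and $\hat R$ for the curvature operator.

\noindent {\bf Theorem 3} \thinspace {\it
\begin{enumerate}
\item A closed ANCO manifold $M^n$ is diffeomorphic to a torus or satisfies $b(M)\le\frac34\cdot2^n$.
\item For all $n$ and $\eta>0$ there is $\eps>0$ with the following property. Let $M^n$ be closed with $\diam M\le1$ and $\hat R\ge-\eps$, and let $\Ric\ge\eta$ on a subset of volume at least $\eta\vol M$. Then there is a simply connected compact symmetric space $S^{\,}$ of dimension $n$ with $b_p(M)\le b_p(S)$ for all $p$. In particular, $b_2(M)\le n/2$ and $b(M)\le2^{n/2}$.
\end{enumerate}}

The bound in (1) is attained by the product of a three-dimensional Heisenberg manifold with a torus, and those in (2) by products of $2$-spheres.

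To construct $G$ we use all eigenforms of the Hodge Laplacian whose eigenvalues tend to zero. That such forms are almost parallel is a familiar consequence of the Bochner technique, see [Be88] and, for $1$-forms, [ACGR03]. The point here is that, unlike the harmonic forms, they are asymptotically closed under every pointwise $O(n)$-equivariant operation. The linear algebra in dimension four which enters Theorem 1 was used by D.~Kotschick for metrics whose harmonic forms are closed under products ([Ko01]).

Our results stop short of a classification. The examples in Theorem 1 are simply connected only for $n=4$, and we do not decide whether simply connected ANCO manifolds are rationally elliptic.

Section 2 collects definitions and the known results which we use. Section 3 constructs the limit holonomy group and proves the theorems above. Section 4 contains further consequences and some open questions.

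\section{Preliminaries on ANCO manifolds}

Manifolds are closed and connected, and cohomology has real coefficients unless others are indicated. All $L^2$ norms refer to the Riemannian measure normalized to have mass one. The letter $C$ denotes constants depending only on the dimension.

\noindent {\bf Definition 2.1} \thinspace {\it An {\rm ANCO sequence} is a sequence of Riemannian $n$-manifolds $(M_i,g_i)$ with $\diam M_i\le1$ and $\hat R_i\ge-\eps_i$, where $1\ge\eps_i\to0$ and $\eps_i\ge 0$. A manifold $M$ {\rm admits ANCO} if there is such a sequence with $M_i=M$ for all $i$.}

Recall that an $A_\infty$-structure on a graded vector space consists of $k$-linear operations $m_k$ of degree $2-k$, where $m_1$ is a differential, $m_2$ is a product, and the higher operations make $m_2$ associative up to homotopy.

\noindent {\bf Definition 2.2} \thinspace {\it Let $A$ be a finite-dimensional graded algebra. The de Rham algebras $\Omega(M_i)$ {\rm degenerate to} $A$ if there are $A_\infty$-structures $(m^i_k)_{k\ge1}$ on the graded vector space $A$, quasi-isomorphic to $\Omega(M_i)$, such that $m^i_2$ converges to the product of $A$ and $m^i_k\to0$ for each $k\ne2$. If $M_i=M$ for all $i$, we call $\Omega(M)$ an {\rm arbitrarily small deformation} of $A$.}

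In this situation $H^*(M_i)=H^*(A,m^i_1)$, so that $b_p(M_i)\le\dim A^p$.

We identify $\Lambda^2\R^n$ with $\lie{so}(n)$, which acts on forms. The Hodge Laplacian satisfies $\Delta=\nabla^*\nabla+W$ with
\begin{equation}\label{weitz}
\langle W\alpha,\alpha\rangle=\sum_s\rho_s\,|\xi_s\cdot\alpha|^2,
\end{equation}
where $\xi_s$ is an orthonormal eigenbasis of $\hat R$ with eigenvalues $\rho_s$ (see [GM75] and [Pe16, Chapter 9]). So $\hat R\ge-\eps$ implies $W\ge-C\eps$.

\noindent {\bf Fact 2.3} \thinspace Let $\diam M\le1$ and $\hat R\ge-1$, and let $H_t$ be the heat semigroup on functions. Then for functions $f$ with mean value $\bar f$ and for forms $\alpha$,
\[\|f-\bar f\|_2\le C\|df\|_2,\qquad\|H_1f\|_\infty\le C\|f\|_2,\qquad|e^{-t\Delta}\alpha|\le e^{Ct}H_t|\alpha|.\]
These are the Poincar\'e inequality, the Li--Yau bound for the heat kernel combined with volume comparison, and semigroup domination (see [Be88], [LY86]). None of them involves the volume. The last two give $\|e^{-\Delta}\alpha\|_\infty\le C\|\alpha\|_2$.

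Next let $E\subset\Omega(M)$ be the sum of the eigenspaces of $\Delta$ below some positive number. Let $P$ be the orthogonal projection onto $E$, and put $h=\delta\Delta^{-1}(1-P)$. Then $P$ commutes with $d$, and $1-P=dh+hd$.

\noindent {\bf Proposition 2.4} \thinspace {\it
\begin{enumerate}
\item {\rm([Me99])} $E$ carries an $A_\infty$-structure quasi-isomorphic to $\Omega(M)$, with $m_1=d$. For $k\ge2$, $m_k$ is a signed sum over the planar binary trees with $k$ leaves, in which one applies the wedge product at each vertex, $h$ along each inner edge, and $P$ at the root.
\item {\rm(Perturbation lemma, see [Cr04])} Let $\Theta$ be exterior multiplication by a closed complex $1$-form, and assume $\|h\|\,\|\Theta\|<1$ on $L^2$. Then
\[D=d+P\Theta(1+h\Theta)^{-1}\]
is a differential on $E\otimes\C$, and $P(1+\Theta h)^{-1}$ is a quasi-isomorphism from $(\Omega(M)\otimes\C,d+\Theta)$ to $(E\otimes\C,D)$.
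\end{enumerate}}

The inverses in (2) preserve smooth forms, because $h$ gains a derivative.

\noindent {\bf Fact 2.5} \thinspace (see [At67, \S\S 2.6, 2.7]) Let $B\subset\C^k$ be a closed ball about $0$. A continuous family $D(z)$, $z\in B$, of differentials on a finite-dimensional graded complex vector space, which is exact on $\partial B$, has an {\it index} in $K(B,\partial B)\cong\Z$. The index is additive, changes sign under a shift of degrees by one, and is invariant under homotopies of such families and under continuous families of quasi-isomorphisms. If $D(z)$ is exact for all $z\neq0$, the index may be computed on any smaller ball. The Koszul complex $(\Lambda^*\C^k,z\wedge)$ has index $1$.

Finally we recall E.~Cartan's description of symmetric spaces (see [Hel01] and, for the cohomology, [GHV76]).

\noindent {\bf Proposition 2.6 (Cartan)} \thinspace {\it Let $R_0$ be a nonnegative algebraic curvature operator on $\R^n$ which is annihilated by the natural action of its image $\lie k\subset\lie{so}(n)$. Then $R_0$ is the curvature operator of $V_0\times S$, where $V_0$ is Euclidean and $S$ is a simply connected compact symmetric space. The holonomy group $K$ of $S$ is connected with Lie algebra $\lie k$, and $H^*(S)=(\Lambda^*T_oS)^K$. The orthogonal maps of $T_oS$ which preserve $R_0$ are the differentials of the isometries fixing $o$, and they form a group with identity component $K$.}

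\section{The Limit Holonomy Group \\ of an ANCO Sequence}

The following is the precise form of Theorem 2.

\noindent {\bf Theorem 3.1} \thinspace {\it Let $(M_i,g_i)$ be an ANCO sequence. After passing to a subsequence, there are a closed subgroup $G\subset O(n)$, a simply connected compact symmetric space $S$, possibly a point, and a $G$-invariant orthogonal splitting $\R^n=V_0\oplus T_oS$ with the following properties.
\begin{enumerate}
\item The algebras $\Omega(M_i)$ degenerate to $A=(\Lambda^*\R^n)^G$.
\item The holonomy group $K$ of $S$ is a normal subgroup of $G$, the group $G$ acts on $S$ by isometries, and $A=\big(\Lambda^*V_0\otimes H^*(S)\big)^{G/K}$.
\item The $\dim V_0$ smallest eigenvalues of $\Ric(g_i)$ tend to zero in measure.
\end{enumerate}}

Theorem 1 rests on the next result. Here $b^\pm(F)$ are the numbers of positive and negative squares of the intersection form of $F$.

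\noindent {\bf Theorem 3.2} \thinspace {\it Let $F\to M\to T^k$, $k\ge0$, be a fibre bundle, where $F$ is an oriented $4$-manifold with $b_1(F)=0$ and $\pi_1(T^k)$ acts trivially on $H^*(F)$. If $M$ admits ANCO, then $b^+(F)$ and $b^-(F)$ belong to $\{0,1,3\}$.}

Notice that $A$ may be larger than $H^*(M)$, as happens for nilmanifolds. The main step in the proof of Theorem 3.2 is to exclude this. We derive both theorems from the following proposition.

\noindent {\bf Main Proposition 3.3} \thinspace {\it Let $(M_i,g_i)$ be an ANCO sequence. After passing to a subsequence, there are a closed subgroup $G\subset O(n)$ with Lie algebra $\lie g$, a homogeneous orthonormal basis $a_1,\dots,a_N$ of $A=(\Lambda^*\R^n)^G$, $L^2$-orthonormal eigenforms $\alpha^i_1,\dots,\alpha^i_N$ on $M_i$ of the same degrees, and measurable orthonormal frames $u_i(x):\R^n\to T_xM_i$ such that:
\begin{enumerate}
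\item The eigenvalues of the $\alpha^i_j$ tend to zero, and all other eigenvalues of $\Delta$ are at least some $c>0$ independent of $i$.
\item The $\alpha^i_j$ are uniformly bounded, and $\|u_i^*\alpha^i_j-a_j\|_2\to0$.
\item If $P_i$ is the projection onto the span $E_i$ of the $\alpha^i_j$, then
$\|(1-P_i)(\alpha^i_j\wedge\alpha^i_l)\|_2\to0$ for all $j,l$.
\item The trace of $u_i^*\hat R_i+\eps_i$ over $\lie g^\perp\subset\Lambda^2\R^n$ tends to zero in measure.
\item The operators $h_i=\delta\Delta^{-1}(1-P_i)$ are uniformly bounded both on $L^2$ and on $L^\infty$.
\end{enumerate}}

\begin{proof}[Proof of Theorem 3.1 using Proposition 3.3]
Identify $E_i$ with $A$ by sending $\alpha^i_j$ to $a_j$, and take the operations of Proposition 2.4(1). By 3.3(1) we have $m^i_1\to0$. By 3.3(2),
\[\langle\alpha^i_j\wedge\alpha^i_l,\alpha^i_r\rangle_{L^2}\longrightarrow\langle a_j\wedge a_l,a_r\rangle,\]
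so $m^i_2$ converges to the product of $A$. A tree with at least three leaves has a vertex which joins two leaves and is followed by an inner edge. This produces a form $h_i(\alpha^i_j\wedge\alpha^i_l)$, which tends to zero in $L^2$ by 3.3(3) and (5). On the way to the root this form is multiplied by forms which are uniformly bounded, by 3.3(2) and (5), and is acted on by operators which are uniformly bounded on $L^2$. Hence $m^i_k\to0$ for $k\ge3$, which proves (1).

Let $\mathcal C$ be the cone of nonnegative algebraic curvature operators with image in $\lie g$. The image of a sum of nonnegative operators is the sum of their images. So an element of $\mathcal C$ of maximal rank has an image $\lie k$ which contains the image of every element of $\mathcal C$. Averaging over $G$, we obtain a $G$-invariant $R_0\in\mathcal C$ with image $\lie k$. Since $\lie k\subset\lie g$, Proposition 2.6 applies to $R_0$ and gives the splitting and (2). It also shows that every element of $\lie g$ acts on $T_oS$ as an element of $\lie k$. Therefore
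\[\lie g=\lie g_0\oplus\lie k,\qquad\lie g_0=\lie g\cap\Lambda^2V_0.\]

Now let $R$ be any nonnegative algebraic curvature operator, and let $R'$ be its compression to $\Lambda^2V_0$, extended by zero. This is again a nonnegative algebraic curvature operator. If its trace over $\lie g^\perp$ vanishes, then $R'\in\mathcal C$, so its image lies in $\lie k\cap\Lambda^2V_0=0$. By compactness there is thus a constant $\kappa$, independent of $R$, with
\[\tr R'\le\kappa\tr_{\lie g^\perp}R'\le\kappa\tr_{\lie g^\perp}R.\]
Moreover, $V_0\wedge T_oS\subset\lie g^\perp$. Hence the trace of the Ricci tensor of $R$ over $V_0$ is at most $(2\kappa+1)\tr_{\lie g^\perp}R$. Applying this to $R=u_i^*\hat R_i+\eps_i$ and using 3.3(4), we get (3).
\end{proof}

\begin{proof}[Proof of Theorem 3.2 using Proposition 3.3]
We may assume $b_2(F)>0$. In the Serre spectral sequence of the bundle only the rows $0$, $2$ and $4$ are nonzero, so $d_2=0$. If $x\in H^2(F)$ and $x^2\ne0$, then $0=d_3(x^3)=3x^2d_3x$ gives $d_3x=0$. Such classes generate $H^*(F)$, so the sequence degenerates. Hence $H^1(M)=H^1(T^k)$, and $H^*(M)$ is a free module over $\Lambda^*H^1(M)$ on lifts of a basis of $H^*(F)$. In particular
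\begin{equation}\label{betti}
b(M)=2^k\,b(F)=2^k\,\chi(F).
\end{equation}

Apply Proposition 3.3 to an ANCO sequence on $M$. Exactly $k$ of the $\alpha^i_j$ are harmonic $1$-forms. Passing to a subsequence and renumbering, we may assume that they are $\alpha^i_1,\dots,\alpha^i_k$. Then $G$ fixes $U=\mathrm{span}(a_1,\dots,a_k)$ pointwise. As $M$ is orientable, $A^n\neq0$ and $G\subset SO(n)$. Thus $G\subset SO(U^\perp)=SO(4)$ and
\[A=\Lambda^*U\otimes A',\qquad A'=(\Lambda^*\R^4)^G.\]
We claim that the Euler characteristic of the graded space $A'$ is
\begin{equation}\label{euler}
\chi(A')=\chi(F).
\end{equation}
For $k=0$ this holds because $(E_i,d)$ has the cohomology of $M$.

Let $k>0$. For $z\in\C^k$ put $\theta_z=\sum_jz_j\alpha^i_j$ and $\Theta_z=\theta_z\wedge$. By 3.3(2) and (5) there is a closed ball $B$ about $0$, independent of $i$, on which
\[\|\theta_z\|_\infty\le1\qquad\text{and}\qquad\|h_i\|\,\|\Theta_z\|\le\tfrac12.\]
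Proposition 2.4(2) gives differentials $D_i(z)$ on $E_i\otimes\C$ for $z\in B$. They compute the cohomology of $M$ with coefficients in the flat line bundle $(\C,d+\theta_z)$.

This line bundle is pulled back from a flat line bundle $L_z$ on $T^k$, and $L_z$ is nontrivial for $z\ne0$. Indeed, $\pi_1(M)$ is generated by loops of length at most $3$. On these loops the periods of $\theta_z$ have modulus less than $2\pi$ and are not all zero. Consequently $H^*(T^k;L_z)=0$, and by the Serre spectral sequence $D_i(z)$ is exact for all $z\in B\setminus\{0\}$. We compute the index of $D_i$ in two ways.

First, choose closed forms $\tilde w$ on $M$ representing lifts of the classes $w\in H^*(F)$, linearly in $w$. The assignment
\[e_{j_1}\wedge\dots\wedge e_{j_p}\otimes w\longmapsto\alpha^i_{j_1}\wedge\dots\wedge\alpha^i_{j_p}\wedge\tilde w\]
is a chain map from $(\Lambda^*\C^k\otimes H^*(F),z\wedge)$ to $(\Omega(M)\otimes\C,d+\Theta_z)$. Composing it with $P_i(1+\Theta_zh_i)^{-1}$, we get a continuous family of chain maps into $(E_i\otimes\C,D_i(z))$. It is a quasi-isomorphism at $z=0$, and hence for $z$ near $0$, since exactness of the mapping cone is an open condition. By Fact 2.5, the index of $D_i$ is $\chi(F)$.

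Second, $d|_{E_i}\to0$ by 3.3(1), and $h_i\Theta_z|_{E_i}\to0$ in $L^2$ by 3.3(3). Therefore $D_i(z)$ converges, uniformly on $B$, to exterior multiplication by $\sum_jz_ja_j$ on $\Lambda^*U\otimes A'\otimes\C$. The limit is exact on $\partial B$ and has index $\chi(A')$. For large $i$, the linear homotopy from $D_i+D_i^*$ to its limit is invertible on $\partial B$, so $D_i$ has the same index. This proves \eqref{euler}.

If $A'$ contained a nonzero $1$-form, multiplication by it would be an exact differential on $A'$, contradicting $\chi(A')=\chi(F)>0$. Using the Hodge star we conclude that $A'$ has no elements of odd degree. So $\dim A'=\chi(F)$, and by \eqref{betti} we have $\dim E_i=\dim A=b(M)$. In other words, all forms in $E_i$ are harmonic.

The degree two part of $A'$ is $A^+\oplus A^-$, where $A^\pm$ is the fixed space of $G$ in $\Lambda^\pm\R^4$. Since $G$ acts on $\Lambda^\pm\R^4$ through $SO(3)$, and a rotation of $\R^3$ which fixes a plane pointwise is trivial,
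\[\dim A^\pm\in\{0,1,3\},\qquad\dim A^++\dim A^-=b_2(F).\]
Consider on the $2$-forms in $E_i$ the symmetric bilinear form
\[q_i(\beta,\gamma)=\frac1{\vol(M,g_i)}\int_M\beta\wedge\gamma\wedge\alpha^i_1\wedge\dots\wedge\alpha^i_k.\]
It is a nonzero multiple of the pull-back of the intersection form under the surjection $H^2(M)\to H^2(F)$. So its numbers of positive and negative squares are $b^+(F)$ and $b^-(F)$, in some order. By 3.3(2), $\pm q_i$ converges to a form for which these numbers are $\dim A^+$ and $\dim A^-$. Neither number can increase in the limit, and their sum is unchanged. So the two pairs agree up to order.
\end{proof}

The proof of Proposition 3.3 uses two lemmas. Call a sequence of forms $\beta_i$ on $M_i$ {\it almost parallel} if $\sup_i\|\beta_i\|_\infty<\infty$ and $\|\nabla\beta_i\|_2\to0$.

\noindent {\bf Lemma 3.4} \thinspace {\it Let $\alpha^i=(\alpha^i_1,\dots,\alpha^i_N)$ be almost parallel forms on an ANCO sequence. After passing to a subsequence, there is $a\in(\Lambda^*\R^n)^N$ such that $\|u_i^*\alpha^i-a\|_2\to0$, where $u_i(x)$ is a measurably chosen orthonormal frame minimizing $|u^*\alpha^i(x)-a|$.}

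\begin{proof}
The values of $\alpha^i$ in orthonormal frames lie in a fixed closed ball $Q\subset(\Lambda^*\R^n)^N$, so $\alpha^i$ defines a map $M_i\to Q/O(n)$. Along a subsequence, the images of the normalized Riemannian measures converge weakly to a probability measure $\mu$.

Let $f$ be an $O(n)$-invariant polynomial. Then $f(\alpha^i)$ is a smooth function on $M_i$ whose differential is bounded by $\sup_Q|df|\cdot|\nabla\alpha^i|$. By the Poincar\'e inequality its variance tends to zero. So $f$ is constant on the support of $\mu$. Invariant polynomials separate the orbits of a compact group, and therefore $\mu$ is concentrated on a single orbit $O(n)a$. The claim follows by integrating the squared distance from this orbit.
\end{proof}

\noindent {\bf Lemma 3.5} \thinspace {\it If $\hat R\ge-1$, then $\|\delta e^{-t\Delta}\alpha\|_\infty\le Ct^{-1/2}\|\alpha\|_\infty$ for $0<t\le2$.}

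\begin{proof}
Put $\alpha_s=e^{-s\Delta}\alpha$. The Weitzenb\"ock formula gives
\[(\partial_s+\Delta)|\alpha_s|^2\le-2|\nabla\alpha_s|^2+C|\alpha_s|^2.\]
We apply $H_{t-s}$ and integrate over $s$. Since $|\alpha_s|\le C\|\alpha\|_\infty$, this yields
\[\int_0^tH_{t-s}|\nabla\alpha_s|^2\,ds\le C\|\alpha\|_\infty^2.\]
As $\delta$ commutes with $\Delta$, domination and the Cauchy--Schwarz inequality show that $|\delta\alpha_t|^2\le CH_{t-s}|\delta\alpha_s|^2\le CH_{t-s}|\nabla\alpha_s|^2$ for each $s\in[0,t]$. Hence $t|\delta\alpha_t|^2\le C\|\alpha\|^2_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition 3.3]
Let $\lambda^i_1\le\lambda^i_2\le\dots$ be the eigenvalues of $\Delta$ on forms of all degrees, with homogeneous orthonormal eigenforms $\alpha^i_j$. By a diagonal argument we may assume that, for each $j$, the numbers $\lambda^i_j$ converge in $[0,\infty]$ and the degree of $\alpha^i_j$ is eventually constant.

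Suppose that $\lambda^i_N\to0$. For $j\le N$, Fact 2.3 and the Weitzenb\"ock formula give
\[\|\alpha^i_j\|_\infty\le Ce^{\lambda^i_j},\qquad\|\nabla\alpha^i_j\|_2^2\le\lambda^i_j+C\eps_i.\]
So these forms are almost parallel, and Lemma 3.4 provides $a=(a_1,\dots,a_N)$ and frames $u_i$ satisfying (2). The $a_j$ are orthonormal, because the $\alpha^i_j$ are orthonormal in $L^2$. In particular $N\le2^n$. We can therefore take $N$ maximal, and then (1) holds.

Every almost parallel sequence $\beta_i$ now satisfies
\begin{equation}\label{gap}
c\,\|(1-P_i)\beta_i\|_2^2\le\|d\beta_i\|_2^2+\|\delta\beta_i\|_2^2\le C\|\nabla\beta_i\|_2^2\longrightarrow0.
\end{equation}
Applied to $\alpha^i_j\wedge\alpha^i_l$, this proves (3).

Let $G\subset O(n)$ be the stabilizer of $a$. We have to show that the $a_j$ span $A=(\Lambda^*\R^n)^G$. If $\beta\in A$, then $\gamma a\mapsto\gamma\beta$ is a well-defined smooth equivariant map on the orbit $O(n)a$. Extending it smoothly and averaging over $O(n)$, we get a smooth equivariant map
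\[\Phi:(\Lambda^*\R^n)^N\to\Lambda^*\R^n,\qquad\Phi(a)=\beta.\]
By equivariance, $\beta_i=\Phi(\alpha^i)$ is a well-defined smooth form on $M_i$, and $\nabla\beta_i=d\Phi(\nabla\alpha^i)$. So $\beta_i$ is almost parallel. By (2) we have $u_i^*\beta_i\to\beta$ and $u_i^*P_i\beta_i\to\sum_j\langle\beta,a_j\rangle a_j$ in $L^2$. By \eqref{gap} the two limits agree, as required.

For (4), let $\pi$ be the nearest point projection onto $O(n)a$. It is smooth and equivariant on a compact invariant neighbourhood $Y$ of the orbit. Outside a set whose measure tends to zero we have $u_i^*\alpha^i(x)\in Y$, and then $\pi(u_i^*\alpha^i(x))=a$ by the choice of $u_i$. Hence $\xi\cdot a=d\pi(\xi\cdot u_i^*\alpha^i(x))$ for all $\xi\in\lie{so}(n)$. The kernel of $\xi\mapsto\xi\cdot a$ is $\lie g$. So the component $\xi^\perp$ of $\xi$ in $\lie g^\perp$ satisfies
\[|\xi^\perp|^2\le\kappa\,|\xi\cdot u_i^*\alpha^i(x)|^2\]
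with a constant $\kappa$ depending only on $a$ and $Y$. We apply this to an eigenbasis $\xi_s$ of $u_i^*\hat R_i$ and sum with the nonnegative weights $\rho_s+\eps_i$. At these points we obtain
\[\tr_{\lie g^\perp}(u_i^*\hat R_i+\eps_i)\le\kappa\sum_{j,s}(\rho_s+\eps_i)\,|\xi_s\cdot u_i^*\alpha^i_j|^2.\]
The sum on the right is nonnegative on all of $M_i$. By \eqref{weitz} its mean value is at most $\sum_j(\lambda^i_j+C\eps_i)$, which tends to zero. This proves (4).

Finally, $\|h_i\|\le c^{-1/2}$ on $L^2$. For the bound on $L^\infty$ we write
\[h_i\alpha=\int_0^\infty\delta e^{-t\Delta}(1-P_i)\alpha\,dt.\]
By (2) the projections $P_i$ are uniformly bounded on $L^\infty$, so Lemma 3.5 controls the integral over $[0,2]$. For $t\ge2$, Lemma 3.5, Fact 2.3 and (1) give
\[\|\delta e^{-\Delta}e^{-\Delta}e^{-(t-2)\Delta}(1-P_i)\alpha\|_\infty\le Ce^{-c(t-2)}\|\alpha\|_2\le Ce^{-c(t-2)}\|\alpha\|_\infty.\]
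This proves (5).
\end{proof}

Theorem 2 is the case $M_i=M$ of Theorem 3.1(1). We now turn to the other two theorems of the introduction.

\begin{proof}[Proof of Theorem 1]
Let $F=\CP^2\#\CP^2$. By Cheeger ([Ch73]) it has a metric of nonnegative sectional curvature. Since $b^+(F)=2$, Theorem 3.2 shows that no $F$-bundle over a torus with connected structure group admits ANCO. This proves the first assertion.

For the second we use Totaro's description ([To02]) of $F$ as the quotient of $S^3\times S^3\subset\C^2\times\C^2$ by the free action
\[(s,t)\cdot(z_1,z_2,z_3,z_4)=(sz_1,\,stz_2,\,tz_3,\,s^2tz_4)\]
of $T^2$. The quotient metric has nonnegative sectional curvature, and rotation of $z_1$ induces an isometric circle action on $F$. Let $Z_m\to T^2$ be the principal circle bundle with Euler number $m\ge1$, and put
\[M_m=(Z_m\times_{S^1}F)\times T^{n-6}.\]
The nilmanifold $Z_m$ has $S^1$-invariant almost flat metrics, so by O'Neill's formula $M_m$ has almost nonnegative sectional curvature. It is an $F$-bundle over $T^{n-4}$ with structure group $S^1$, and so it does not admit ANCO.

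It remains to recover $m$ from the homotopy type. The Gysin sequences of the two spheres give
\[H^*(M_m;\Z)=H^*(T^{n-4};\Z)[x,y]\big/\big((x+mw)(x+y),\ y(2x+y)\big),\]
where $w$ generates the second cohomology of the base of $Z_m$. This is a free module over $H^*(T^{n-4};\Z)$ with basis $1,x,y,xy$. Extend the coefficients to the Gaussian integers $\Z[\mathrm i]$, and let $I$ be the ideal generated by $H^1$. Modulo $I$ we have $(px+qy)^2=-((p-q)^2+q^2)\,xy$. So if a class $v$ of degree two is primitive and has square zero modulo $I$, then up to a unit and complex conjugation
\[v=v_0+\zeta,\qquad v_0=(1-\mathrm i)x+y,\qquad\zeta\in I^2.\]
The relations give $v_0^2=2\mathrm im\,w(x+y)$ and $v_0^3=-2\mathrm im\,wxy$. In particular $v_0^2\in I^2$, so that $v^3\equiv v_0^3$ modulo $I^4$. Thus, for every such $v$, the class $v^3$ is $2m$ times a primitive element of $H^*(M_m;\Z[\mathrm i])/I^4$. Hence the $M_m$ are of pairwise distinct homotopy type.
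\end{proof}

\begin{proof}[Proof of Theorem 3]
(1) Let $G$ and $A$ be as in Theorem 3.1. Suppose first that $G$ contains an element $\gamma\ne1$. Choose an eigenbasis $v_1,\dots,v_n$ of $\gamma$ on $\C^n$ with $\gamma v_1\ne v_1$. For each monomial $\beta$ in $v_2,\dots,v_n$, at most one of $\beta$ and $v_1\wedge\beta$ is invariant. Hence $b(M)\le\dim A\le2^{n-1}$.

Now let $A=\Lambda^*\R^n$. If $m^i_1=0$ for some $i$, then $b_1(M)=n$, and $M$ is diffeomorphic to a torus by Yamaguchi's theorem on almost nonnegative sectional curvature ([Ya91]). Otherwise a subsequence of $m^i_1/\|m^i_1\|$ converges to some $\partial\ne0$. Since $m^i_1$ is a derivation of $m^i_2$, the limit $\partial$ is a derivation of $\Lambda^*\R^n$. So $\partial\theta\ne0$ for some $1$-form $\theta$. Choose a basis in which $\partial\theta$ contains the monomial $e_1\wedge e_2$. Then multiplication by $\partial\theta$ is injective on the forms in $e_3,\dots,e_n$. From
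\[\partial(\theta\wedge\beta)+\theta\wedge\partial\beta=\partial\theta\wedge\beta\]
we get $2\rank\partial\ge2^{n-2}$. For large $i$ it follows that
\[b(M)=2^n-2\rank m^i_1\le2^n-2\rank\partial\le\tfrac34\cdot2^n.\]

(2) If no $\eps$ works, there is an ANCO sequence of counterexamples. Apply Theorem 3.1 to it. The assumption on the Ricci curvature and 3.1(3) force $V_0=0$. Then $A\subset H^*(S)$ by 3.1(2), and $b_p(M_i)\le\dim A^p\le b_p(S)$ for all $p$, a contradiction.

The two numerical bounds are properties of $S$. The number $b_2(S)$ counts the irreducible Hermitian factors, so it is at most $n/2$. By [GHV76], the Poincar\'e polynomial of $S$ has the form
\[\prod_j\frac{1-t^{2q_j}}{1-t^{2p_j}}\ \prod_l(1+t^{r_l}),\qquad q_j\ge p_j\ge1,\quad r_l\ge3.\]
Its degree is $n=\sum_j2(q_j-p_j)+\sum_lr_l$, and $q_j/p_j\le2^{q_j-p_j}$. Hence $b(S)\le2^{n/2}$.
\end{proof}

\section{Further Remarks and Open Questions}

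Under the additional hypothesis of Theorem 3(2) there are simply connected examples in all even dimensions.

\noindent {\bf Remark 4.1} \thinspace For $m\ge2$, the manifold $M=(\CP^2\#\CP^2)\times(S^2)^{m-2}$ carries no ANCO sequence with $\Ric\ge\eta>0$. Indeed, we would have $V_0=0$, and $b_2(M)=m$ would force $S=(S^2)^m$. Since $b(M)=2^m$, it follows that $A=H^*(S)$ and that $E_i$ consists of harmonic forms. So in suitable bases the polynomials $\beta\mapsto\vol(M,g_i)^{-1}\int_M\beta^m$ on $H^2(M)$ would converge, up to sign, to a nonzero multiple of $x_1\cdots x_m$. But each of them is a product of $m$ linear factors of which two are complex conjugate. This property passes to nonzero limits, and $x_1\cdots x_m$ does not have it.

Question 4.5 of [HST13] asks whether ANCO manifolds are rationally elliptic. If $G$ acts on invariant forms only through $K$, then $A$ is the cohomology algebra of the product of $S$ with a torus, which is elliptic. This suggests:

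\noindent {\bf Question 4.2} \thinspace {\it If $M$ is simply connected, is $A=\Lambda^*V_0\otimes H^*(S)$ in Theorem 3.1?}

The arguments of Section 3 cannot decide this, since they apply equally to orbifolds. The flat orbifold $T^4/\{\pm1\}$ has a simply connected underlying space, with $G=\{\pm1\}$ and $b^\pm=3$. For the same reason they leave the value $3$ open in Theorem 3.2.

\noindent {\bf Question 4.3} \thinspace {\it Does every simply connected ANCO $4$-manifold satisfy $b^\pm\le1$?}

A positive answer to Question 4.2 would imply this.

\noindent {\bf Question 4.4} \thinspace {\it Does $(\CP^2\#\CP^2)\times S^k$ admit ANCO for some $k\ge2$? Is there a simply connected compact homogeneous space which does not admit ANCO?}

Theorem 2 alone gives no obstruction for homogeneous spaces. If $L$ is a compact connected Lie group and $H$ a closed subgroup, then the $L$-invariant forms on $L/H$ are $(\Lambda^*T_o(L/H))^H$, and rescaling makes their differential arbitrarily small.

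\small
\begin{thebibliography}{ACGR03}

\bibitem[ACGR03]{ACGR03} Aubry, E.; Colbois, B.; Ghanaat, P.; Ruh, E. A. {\it Curvature, Harnack's inequality, and a spectral characterization of nilmanifolds.} Ann. Global Anal. Geom. 23 (2003), 227--246.

\bibitem[At67]{At67} Atiyah, M. F. {\it $K$-theory.} W. A. Benjamin, New York, 1967.

\bibitem[BCW19]{BCW19} Bamler, R. H.; Cabezas-Rivas, E.; Wilking, B. {\it The Ricci flow under almost non-negative curvature conditions.} Invent. Math. 217 (2019), 95--126.

\bibitem[Be88]{Be88} B\'erard, P. H. {\it From vanishing theorems to estimating theorems: the Bochner technique revisited.} Bull. Amer. Math. Soc. (N.S.) 19 (1988), 371--406.

\bibitem[Ca26]{Ca26} Cai, J.-B. {\it Euler characteristic of closed manifolds with almost nonnegative curvature operator.} Preprint, 2026, arXiv:2603.23932.

\bibitem[Ch73]{Ch73} Cheeger, J. {\it Some examples of manifolds of nonnegative curvature.} J. Differential Geom. 8 (1973), 623--628.

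\bibitem[Cr04]{Cr04} Crainic, M. {\it On the perturbation lemma, and deformations.} Preprint, 2004, arXiv:math/0403266.

\bibitem[GHV76]{GHV76} Greub, W.; Halperin, S.; Vanstone, R. {\it Connections, curvature, and cohomology. Vol. III.} Academic Press, New York, 1976.

\bibitem[GM75]{GM75} Gallot, S.; Meyer, D. {\it Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne.} J. Math. Pures Appl. (9) 54 (1975), 259--284.

\bibitem[Hel01]{Hel01} Helgason, S. {\it Differential geometry, Lie groups, and symmetric spaces.} Graduate Studies in Mathematics, 34. American Mathematical Society, Providence, RI, 2001.

\bibitem[HST13]{HST13} Herrmann, M.; Sebastian, D.; Tuschmann, W. {\it Manifolds with almost nonnegative curvature operator and principal bundles.} Ann. Global Anal. Geom. 44 (2013), 391--399, arXiv:1204.6676.

\bibitem[HZ26]{HZ26} Huang, T.; Zhang, P. {\it Schr\"odinger operators, integral curvature, and the Euler characteristic of Riemannian manifolds.} Preprint, 2026, arXiv:2601.12440.

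\bibitem[Ko01]{Ko01} Kotschick, D. {\it On products of harmonic forms.} Duke Math. J. 107 (2001), 521--531.

\bibitem[Lo14]{Lo14} Lott, J. {\it Collapsing with a lower bound on the curvature operator.} Adv. Math. 256 (2014), 291--317.

\bibitem[LY86]{LY86} Li, P.; Yau, S.-T. {\it On the parabolic kernel of the Schr\"odinger operator.} Acta Math. 156 (1986), 153--201.

\bibitem[Me99]{Me99} Merkulov, S. A. {\it Strong homotopy algebras of a K\"ahler manifold.} Internat. Math. Res. Notices 1999, no. 3, 153--164.

\bibitem[Pe16]{Pe16} Petersen, P. {\it Riemannian geometry.} Third edition. Graduate Texts in Mathematics, 171. Springer, Cham, 2016.

\bibitem[To02]{To02} Totaro, B. {\it Cheeger manifolds and the classification of biquotients.} J. Differential Geom. 61 (2002), 397--451.

\bibitem[Ya91]{Ya91} Yamaguchi, T. {\it Collapsing and pinching under a lower curvature bound.} Ann. of Math. (2) 133 (1991), 317--357.

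\end{thebibliography}

\end{document}
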